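\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\upshape(\roman*)}

\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\negl}{n^{-\omega(1)}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}

\title[The number of Hamilton cycles in Dirac hypergraphs]{An asymptotic formula for the number of Hamilton cycles in Dirac hypergraphs}
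\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Glock, Gould, Joos, K\"uhn and Osthus showed that an $n$-vertex $k$-graph~$G$ with minimum codegree $\delta n$, where $\delta>1/2$, has $\exp(n\ln n-\Theta(n))$ tight Hamilton cycles. Joos and Xie recently proved the lower bound $(\delta-o(1))^n n!$. We determine the number of tight Hamilton cycles of every such~$G$ up to a factor $1+o(1)$, in terms of the entropy and the covariance determinant of a random walk on~$G$. The formula holds for Hamilton $\ell$-cycles for all $0\le\ell<k$, under the asymptotically optimal codegree condition for each~$\ell$. As a corollary, $G$ has $\Omega(\delta^n(n-1)!)$ tight Hamilton cycles, which is best possible up to the constant.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Counting Hamilton cycles in graphs}
When a degree condition forces a Hamilton cycle, it usually forces a great many. The basic example is Dirac's condition~\cite{D} that an $n$-vertex graph has minimum degree at least $n/2$. S\'ark\"ozy, Selkow and Szemer\'edi~\cite{SSS} found $\exp(n\ln n-\Theta(n))$ Hamilton cycles in every such graph. Cuckler and Kahn~\cite{CKa,CKb} then determined the number up to a factor $\exp(o(n))$, in terms of the largest entropy of a perfect fractional matching.

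For graphs and digraphs, sharper estimates can be obtained through permanents. McCullagh~\cite{McC} gave a determinantal asymptotic formula for the permanent of a doubly stochastic matrix with small entries. Divoux and Wang~\cite{DW} recently turned this into an asymptotic formula for Hamilton cycles, in their work on tournaments.

\subsection{Counting Hamilton cycles in hypergraphs}
Let $G$ be a $k$-uniform hypergraph ($k$-graph) on $n$ vertices. Let $0\le\ell<k$, put $d\coloneqq k-\ell$, and suppose that $d\mid n$. Given an ordering of $V(G)$, consider the $n/d$ cyclic intervals of length $k$ that end at multiples of $d$. If all of them are edges, then they form a \emph{Hamilton $\ell$-cycle}. The cycle is \emph{tight} if $\ell=k-1$, and it is a perfect matching if $\ell=0$. Let $\Psi_\ell(G)$ be the number of Hamilton $\ell$-cycles in $G$. For example, the complete $k$-graph has $\Psi_{k-1}(K_n^{(k)})=(n-1)!/2$ when $n$ is large.

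The \emph{codegree} of a $(k-1)$-set is the number of edges containing it, and $\delta(G)$ and $\Delta(G)$ denote the least and the greatest codegree. By results of R\"odl, Ruci\'nski and Szemer\'edi~\cite{RRS} and of K\"uhn, Mycroft and Osthus~\cite{KMO}, the minimum codegree threshold for a Hamilton $\ell$-cycle is $(\delta_{k,\ell}+o(1))n$, where
\[
\delta_{k,\ell}\coloneqq\frac12\quad\text{if }d\mid k,\qquad\qquad \delta_{k,\ell}\coloneqq\frac1{d\lceil k/d\rceil}\quad\text{otherwise}.
\]

Suppose first that $\delta(G)\ge\delta n$ for a fixed $\delta>1/2$. Glock, Gould, Joos, K\"uhn and Osthus~\cite{GGJKO} proved that $\Psi_{k-1}(G)=\exp(n\ln n-\Theta(n))$, and they asked for a formula that reflects the structure of~$G$. The bound
\begin{equation}\label{eq:known}
\Psi_\ell(G)\ge \exp(-o(n))\,\delta^{n/d}\,\Psi_\ell(K_n^{(k)})
\end{equation}
is due to Ferber, Krivelevich and Sudakov~\cite{FKS} for $\ell<k/2$, to Ferber, Hardiman and Mond~\cite{FHM} for $\ell\le k-2$, and to Joos and Xie~\cite{JX} for tight cycles. Joos and Xie deduce it from a lower bound in terms of perfect fractional matchings. That bound is sharp up to $\exp(o(n))$ when all codegrees are nearly equal, but in general it loses an exponential factor (see Section~\ref{sec:remarks}). For perfect matchings, Kwan, Safavi and Wang~\cite{KSW} determined $\Psi_0(G)$ up to $\exp(o(n))$. Under the weaker assumption $\delta>\delta_{k,\ell}$, Montgomery and Pavez-Sign\'e~\cite{MP} showed that $\Psi_\ell(G)=\exp(n\ln n-\Theta(n))$ for $\ell\geq1$.

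\subsection{The main result}
We determine $\Psi_\ell(G)$ up to a factor $1+o(1)$ in all these cases. An \emph{ordered edge} is a $k$-tuple $e$ whose entries form an edge. Write $e^-$ for its first $\ell$ entries, $e^+$ for its last $\ell$ entries, and $e^\circ$ for its last $d$ entries. A probability distribution $\q$ on the ordered edges is a \emph{circulation} if, for $e$ drawn from $\q$, the tuples $e^-$ and $e^+$ have the same law. It is \emph{balanced} if also $\pr[v\in e^\circ]=d/n$ for every vertex $v$. With $H$ denoting entropy to base $\mathrm e$, put
\[
h(\q)\coloneqq \tfrac1d\,H(e\mid e^-),\qquad h_\ell(G)\coloneqq\max\{h(\q)\colon \q\text{ is a balanced circulation}\}.
\]
In our setting the maximum is attained by a unique $\q$ (Lemma~\ref{normal}). Let $(E_g)_{g\in\bZ}$ be the stationary Markov chain in which $E_{g+1}$ is drawn from this $\q$ conditioned on $E_{g+1}^-=E_g^+$, and let $Y_g\coloneqq E_g^\circ$. We call this chain the \emph{maximum entropy walk}. Define an $n\times n$ matrix $\Sigma$ by
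\begin{equation}\label{eq:Sigma}
\Sigma(u,v)\coloneqq\frac1n+\frac nd\sum_{g\in\bZ}\left(\pr[u\in Y_0,\ v\in Y_g]-\frac{d^2}{n^2}\right).
\end{equation}

\begin{theorem}\label{main}
Fix $k\ge2$, $0\le \ell<k$ and $\gamma>0$. Let $n$ be a sufficiently large multiple of $k-\ell$, and let $G$ be an $n$-vertex $k$-graph with $\delta(G)\ge(\delta_{k,\ell}+\gamma)n$. Then $\det\Sigma=\Theta(1)$ and
\[
\Psi_\ell(G)=\bigl(1+O(n^{-1/7})\bigr)\,\frac{\Psi_\ell(K_n^{(k)})}{\sqrt{\det\Sigma}}\left(\frac{\mathrm e^{h_\ell(G)}}{n}\right)^{n}.
\]
\end{theorem}

For $k=2$ this is a formula of the kind found in~\cite{DW,McC}, so the interest lies in the case $k\ge3$. The theorem also replaces the factor $\exp(-o(n))$ in~\eqref{eq:known} by a constant.

\begin{cor}\label{cor}
For all $k\ge2$ and $\gamma>0$ there is $C>0$ such that the following holds for $0\le\ell<k$ and every large multiple $n$ of $d=k-\ell$. If $G$ is an $n$-vertex $k$-graph with $\delta(G)\ge(1/2+\gamma)n$, then
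\[
\frac1C\left(\frac{\delta(G)}n\right)^{n/d}\le\frac{\Psi_\ell(G)}{\Psi_\ell(K_n^{(k)})}\le C\left(\frac{\Delta(G)}n\right)^{n/d}.
\]
\end{cor}

Fix $\delta\in(1/2,1)$, and take as edges the $k$-subsets of $\bZ_n$ whose sum lies in a given set of $\lceil\delta n\rceil+k$ residues. All codegrees then lie between $\delta n$ and $\delta n+k+1$. So the least possible number of tight Hamilton cycles subject to $\delta(G)\ge\delta n$ is $\Theta(\delta^n(n-1)!)$.

\section{Sketch of the proof of Theorem~\ref{main}}
\subsection{Basic notation}
We write $V\coloneqq V(G)$. The set of $m$-tuples of distinct elements of $U$ is $(U)_m$, and $(n)_m\coloneqq n!/(n-m)!$. Sequences are concatenated by juxtaposition, and we treat a sequence as a set where this is convenient. A \emph{state} is an element of $(V)_\ell$. A \emph{walk with $m$ steps} is a sequence $x\in V^{\ell+md}$ whose \emph{steps} $(x_{id+1},\dots,x_{id+k})$, for $0\le i<m$, are ordered edges. It goes \emph{from} the state formed by its first $\ell$ entries \emph{to} the state formed by its last $\ell$ entries. A \emph{path} is a walk with distinct entries. A \emph{word} is a sequence of vertices whose length is a multiple of $d$. Its \emph{letters} are the consecutive $d$-tuples into which it splits.

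\subsection{Outline of the argument}
In Section~\ref{sec:walk} we show that the maximum entropy walk has transition probabilities of order $n^{-d}$ and mixes rapidly. We give each cycle the product of the transition probabilities along it as its weight. All Hamilton $\ell$-cycles turn out to have the same weight. It therefore suffices to find the total weight $W_t$ of the cycles on $t$ vertices when $t=n$. We prove by induction on $t$ that
\begin{equation}\label{eq:goal}
W_t\approx\frac{(n)_t}{n^t}\det\Bigl(I+\frac tn(\Sigma-I)\Bigr)^{-1/2}.
\end{equation}

Section~\ref{sec:almost} carries out the induction step for $t\le n-2n^{1/3}$. An entropy argument bounds $W_t$ from above by nearly $(n)_t/n^t$. Since~\eqref{eq:goal} says that this bound is almost attained, the vertices missed by a random cycle must behave like a uniformly random set. We then delete a short window from the cycle and compare the ways of refilling it with $m$ and with $m+d$ vertices. This expresses $W_{t+d}/W_t$ through the mean of a quadratic function of the missed set, which we compute from the rotational symmetry of the cycle. For the last $2n^{1/3}$ vertices a less precise estimate of $W_{t+d}/W_t$ is enough. We obtain it in Section~\ref{sec:absorb} by double counting absorbers.

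Several ingredients come from earlier work. Random walks were used to count Hamilton cycles in~\cite{CKb,GGJKO,JX}, and $h(\q)$ appears within the proof in~\cite{JX} for circulations arising from fractional matchings. Our walk is a weighted version of Parry's~\cite{P}. Barvinok and Samorodnitsky~\cite{BS} used vertex scalings to estimate weighted sums of hypergraph matchings. Exposure in a random order is due to Radhakrishnan~\cite{R} and was applied to Hamilton cycles in~\cite{CKa}. Absorbers go back to~\cite{RRS}, and we obtain many short paths from small random subgraphs as in~\cite[Lemma~5.3]{GGJKO}.

\section{Preliminaries}
\subsection{Notation}
An $n$-vertex $k$-graph is \emph{$\gamma$-dense} if its minimum codegree is at least $(\delta_{k,\ell}+\gamma)n$. From now on $k$, $\ell$ and $\gamma$ are fixed, $n$ is large, and $G$ is a $\gamma$-dense $k$-graph on $n$ vertices. Implicit constants depend only on $k$ and $\gamma$. The notation $\tO$ also hides a fixed power of $\ln n$. We write $\negl$ for a quantity of either sign that is uniformly smaller than any fixed power of $1/n$. Put
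\[
L\coloneqq d\lceil\ln^2n\rceil.
\]
For functions $f,\phi$ on a finite set we write $f[\phi]\coloneqq\sum_yf(y)\phi(y)$. For $f\in\bR^V$ and a set or tuple $S$ of vertices, $f(S)\coloneqq\sum_{v\in S}f(v)$. A matrix is \emph{centred} if all its row and column sums vanish.

\subsection{Probabilistic tools}
The relative entropy of two distributions is $\KL(\mu\|\nu)\coloneqq\mu[\ln(\mu/\nu)]$. We use its chain rule and two standard inequalities. If $\mu$ is supported on $A$, and $\psi\geq0$ is positive on the support of $\mu$, then Jensen's inequality gives
\begin{equation}\label{eq:var}
\KL(\mu\|\nu)\ge\mu[\ln\psi]-\ln\nu[\psi\one_A].
\end{equation}
For every event $\mathcal E$ we have
\begin{equation}\label{eq:event}
\KL(\mu\|\nu)\ge\mu(\mathcal E)\ln(1/\nu(\mathcal E))-\ln2.
\end{equation}

\begin{lemma}\label{mixture}
Let $\nu_0$ be the uniform distribution on a set of size at most $n$, and let $\nu$ be any distribution on this set. Then $\KL(\nu\|\nu_0)=O(\ln n)\KL(\nu\,\|\,\frac23\nu+\frac13\nu_0)$.
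\end{lemma}
\begin{proof}
The two relative entropies equal $\nu_0[f(\nu/\nu_0)]$ and $\nu_0[g(\nu/\nu_0)]$, where $f(y)=y\ln y-y+1$ and $g(y)=y\ln\frac{3y}{2y+1}-\frac{y-1}3$. Both functions and their derivatives vanish at $1$, and $f''(y)=1/y=(2y+1)^2g''(y)$. Hence $f\le25g$ on $[0,2]$. On $[2,n]$ we have $f(y)\le y\ln n$, while convexity gives $g(y)\ge g(2)(y-1)$.
\end{proof}

\begin{lemma}\label{bonami}
If $f$ is a polynomial of degree at most $3$ in independent uniform signs, then $|f|\ge|\ex f|/2$ with probability at least $9^{-3}/2$.
\end{lemma}
\begin{proof}
Bonami's lemma~\cite[Chapter~9]{OD} states that $\ex f^4\le9^3(\ex f^2)^2$. Apply the Paley--Zygmund inequality to $f^2$ and use $\ex f^2\ge(\ex f)^2$.
\end{proof}

\subsection{Connecting and absorbing paths}
We need the following existence results, which we apply only to subgraphs of bounded order.

\begin{theorem}[\cite{KMO,MP,RRS}]\label{exist}
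Let $G'$ be a $\gamma$-dense $k$-graph on $N$ vertices, where $N$ is large in terms of $k$ and $\gamma$.
\begin{enumerate}
\item If $d\mid N$, then $G'$ has a Hamilton $\ell$-cycle.
\item If $d\mid N-\ell$, then for any disjoint states $s,s'$ of $G'$ there is a spanning path from $s$ to $s'$.
\end{enumerate}
\end{theorem}

Part~(ii) is Lemma~2.6 in the arXiv version of~\cite{MP}, where $\mid$ is misprinted as $\nmid$. Its tight case is~\cite[Lemma~3.7]{GGJKO}. For $\ell=0$ both parts follow from the existence of a tight Hamilton cycle.

\begin{lemma}\label{sample}
Let $R$ be a sufficiently large constant, and let $S\subseteq V$ with $|S|\le2k$. Draw $v_1,\dots,v_R$ independently from a distribution $\theta$ on $V$ with $|n\theta(v)-1|\le\gamma/4$ for all $v$. With probability at least $1-\gamma/100$, these vertices are distinct, they avoid $S$, and $G[S\cup\{v_1,\dots,v_R\}]$ is $\gamma/2$-dense.
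\end{lemma}
\begin{proof}
The first two conditions fail with probability $O(1/n)$. Choose $k-1$ of the $|S|+R$ entries and condition on their values, assumed distinct. Their neighbourhood has $\theta$-measure at least $\delta_{k,\ell}+3\gamma/4$. By Hoeffding's inequality, the probability that it contains fewer than $(\delta_{k,\ell}+\gamma/2)(R+|S|)$ of the other samples is $\exp(-\Omega(R))$. There are at most $(R+2k)^{k-1}$ choices.
\end{proof}

\begin{lemma}\label{paths}
There are constants $m_0$ and $R$ with the following properties.
\begin{enumerate}
\item For all states $s,s'$ there are $\Omega(n^{m_0d-\ell})$ walks with $m_0$ steps from $s$ to $s'$.
\item For every $d$-set $D\subseteq V$ there are a set $\cA_D\subseteq(V\setminus D)_R$ of $\Omega(n^R)$ paths and an injection $a\mapsto a^D$ on $\cA_D$ such that $a^D$ is a path on $a\cup D$ with the same first and last state as $a$.
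\end{enumerate}
\end{lemma}
\begin{proof}
(i): Let $m$ be a large constant. If $s$ and $s'$ are disjoint, apply Lemma~\ref{sample} with $S=s\cup s'$ and $md-\ell$ uniform samples. Theorem~\ref{exist}(ii) then gives $\Omega(n^{md-\ell})$ paths with $m$ steps from $s$ to $s'$. For arbitrary $s,s'$, take $m_0=2m$ and pass through any of the $\Omega(n^\ell)$ states disjoint from both.

(ii): Let $R$ be large with $d\mid R-\ell$. By Lemma~\ref{sample}, there are $\Omega(n^R)$ sets $Q\subseteq V\setminus D$ of size $R$ for which $G[Q]$ and $G[Q\cup D]$ are both $\gamma/2$-dense. For each such $Q$, choose two disjoint states in $Q$ and apply Theorem~\ref{exist}(ii) to both subgraphs.
\end{proof}

\section{The maximum entropy walk}\label{sec:walk}
In this section we construct the optimal circulation and show that it is spread evenly over the ordered edges. For $z\in\bR^V$ and a sequence $x$, write $z^x\coloneqq\prod_iz_{x_i}$.

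\begin{lemma}\label{normal}
There is a unique balanced circulation $\q$ maximising $h$. There are a number $\lambda>0$ and positive functions $z$ on $V$ and $r$ on $(V)_\ell$ such that the probability $p(e)$ of $e$ given $e^-$ under $\q$ satisfies
\begin{equation}\label{eq:p}
p(e)=\frac{z^{e^\circ}r(e^+)}{\lambda\, r(e^-)},\qquad\text{and}\qquad h_\ell(G)=\frac{\ln\lambda}d-\frac1n\sum_v\ln z_v.
\end{equation}
Moreover, $\q(e)=\Theta(n^{-k})$ and $p(e)=\Theta(n^{-d})$ for every ordered edge $e$.
\end{lemma}
\begin{proof}
Given $\y\in\bR^V$, put $z_v\coloneqq\exp(\y_v)$. For states $s,s'$, let $A(s,s')$ be the sum of $z^{e^\circ}$ over the ordered edges with $e^-=s$ and $e^+=s'$. The matrix $A$ is primitive by Lemma~\ref{paths}(i). Let $\lambda=\lambda(\y)$ be its Perron eigenvalue, which is smooth in $\y$, and let $r$ be a positive right eigenvector. The first formula in~\eqref{eq:p} defines the transition probabilities of a Markov chain. Let $\q_\y$ be the law of one step of this chain at stationarity.

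For a circulation $\q$ put $m_\q(v)\coloneqq\pr[v\in e^\circ]/d$. Gibbs' inequality gives $H(e\mid e^-)\le-\q[\ln p]$. The terms involving $r$ cancel, so
\begin{equation}\label{eq:gibbs}
h(\q)+\sum_vm_\q(v)\y_v\le\tfrac1d\ln\lambda(\y),
\end{equation}
with equality exactly when $\q=\q_\y$. In particular, the gradient of $\frac1d\ln\lambda$ at $\y$ is $m_{\q_\y}$. Consider
\[
\Phi(\y)\coloneqq\frac1d\ln\lambda(\y)-\frac1n\sum_v\y_v.
\]
Adding a constant to $\y$ does not change $\Phi$, so we restrict to vectors for which $0$ is a median.

For such a vector there is a distribution $\theta$ as in Lemma~\ref{sample} with $n\theta(v)=1+\gamma/4$ whenever $\y_v>0$ and $n\theta(v)=1-\gamma/4$ whenever $\y_v<0$. Draw $R'$ vertices from $\theta$, where $R'$ is a large constant multiple of $d$. Condition on their being distinct and inducing a $\gamma/2$-dense subgraph. Take an ordering of them that gives an $\ell$-cycle, and choose one of its $R'/d$ ordered edges uniformly. The law $\q'$ of this edge is a circulation. We have $\q'(e)=O(n^{-k})$, so $h(\q')\ge\ln n-O(1)$. Also $m_{\q'}$ is the conditional law of the first sample. By Lemma~\ref{sample} with $S=\{v\}$, we get $|m_{\q'}(v)/\theta(v)-1|\le\gamma/50$. So~\eqref{eq:gibbs} yields
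\[
\Phi(\y)\ge\ln n-O(1)+\frac\gamma{8n}\sum_v|\y_v|.
\]
As $\Phi(0)\le\ln n$, the function $\Phi$ has a minimiser $\y$, and there $\sum_v|\y_v|=O(n)$ and $\lambda=\Theta(n^d)$. The gradient of $\Phi$ vanishes at $\y$, so $\q\coloneqq\q_\y$ is balanced. By~\eqref{eq:gibbs}, it is the unique maximiser of $h$, and~\eqref{eq:p} holds.

It remains to bound $z$ and $r$. Let $\bar s$ denote the reverse of a state $s$. Reversing edges shows that $s\mapsto r(\bar s)z^s$ is a left eigenvector of $A$. Scale $r$ so that
\begin{equation}\label{eq:scale}
\sum_sr(\bar s)z^sr(s)=n^\ell.
\end{equation}
Then the stationary chain follows a given walk $x$ with $m$ steps from $s$ to $s'$ with probability
\begin{equation}\label{eq:walkprob}
n^{-\ell}\lambda^{-m}\,r(\bar s)\,z^x\,r(s').
\end{equation}

There is a set $V'$ with $|V\setminus V'|\le\gamma n/(4k^3)$ on which $z_v=\Theta(1)$. Put $r_0\coloneqq n^{-\ell}\sum_{s\in(V')_\ell}r(s)$. Each entry of the stationary walk equals a given vertex with probability at most $d/n$. So $k$ consecutive steps lie inside $V'$ with probability at least $1/2$. By~\eqref{eq:walkprob} this probability is $O(r_0^2)$, and hence $r_0=\Omega(1)$.

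From any state $s$ we can greedily take $k$ steps whose new vertices lie in $V'$, in $\Omega(n^{kd})$ ways. We can then reach any $s'\in(V')_\ell$ by applying Lemma~\ref{paths}(i) to the $\gamma/2$-dense graph $G[V']$. Thus $\lambda^{-m}A^m(s,s')=\Omega(n^{-\ell})$ for some constant $m$, and so $r(s)=\Omega(r_0)=\Omega(1)$ for all $s$.

Every vertex $v$ is the last entry of $\Omega(n^{k-1})$ ordered edges whose other entries lie in $V'$. By~\eqref{eq:walkprob} we obtain $d/n=\Omega(z_v/n)$, so $z_v=O(1)$. Consequently
\[
r(s)=\lambda^{-k}(A^kr)(s)=O(n^{-\ell})\sum_{s'}z^{s'}r(s')=O(1),
\]
where the last step uses~\eqref{eq:scale} and the lower bound on $r$. Now~\eqref{eq:walkprob} gives $d/n=O(z_v/n)$. Hence $z$ and $r$ are $\Theta(1)$ everywhere, which proves the last assertion.
\end{proof}

Concatenate the letters $Y_g$ of the maximum entropy walk to form a sequence $(X_i)_{i\in\bZ}$, with $Y_0$ ending at position $0$. For $x\in V^m$ put $\pi(x)\coloneqq\pr[(X_{1-m},\dots,X_0)=x]$. The empty sequence has $\pi=1$. By Lemma~\ref{normal}, every state and every walk $x$ of bounded length has $\pi(x)=\Theta(n^{-|x|})$.

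\begin{lemma}[Mixing Lemma]\label{mixing}
The following hold for all words $x,x'$.
\begin{enumerate}
\item Given the earlier entries, each $X_i$ takes any given value with probability $O(1/n)$.
\item $\pi(xx')=O(\pi(x)\pi(x'))$.
\item If $d\mid m$ and $m\ge kd$, then $\sum_{y\in V^m}\pi(xyx')=\bigl(1+O(\exp(-\Omega(m)))\bigr)\pi(x)\pi(x')$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): A step with $i\geq1$ entries still to be chosen has $\Theta(n^{i})$ completions, all of comparable probability. At most $n^{i-1}$ of them continue with a given vertex.

(ii): We may assume that $\pi(xx')>0$. By the Markov property, the ratio $\pi(xx')/(\pi(x)\pi(x'))$ is unchanged if we cut $x'$ down to an initial word of length at least $\ell$. So we may assume that $|x'|<k$. Then $x'$ is the end of $\Omega(n^{k-|x'|})$ ordered edges, so $\pi(x')=\Omega(n^{-|x'|})$. Now apply~(i).

(iii): Let $P$ be the transition matrix on states. Lemma~\ref{paths}(i) gives $P^{m_0}(s,s')=\Omega(\pi(s'))$. By Doeblin's coupling, $P^i(s,\cdot)$ is within $O(\exp(-\Omega(i)))$ of $\pi$ in total variation. Since $P^k(s,s')=O(n^{-\ell})=O(\pi(s'))$, it follows that $P^{i+k}(s,s')=(1+O(\exp(-\Omega(i))))\pi(s')$. This implies~(iii).
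\end{proof}

Put $K\coloneqq\Sigma-I$. By Lemma~\ref{mixing}, the summand in~\eqref{eq:Sigma} is $O(n^{-2}\exp(-\Omega(|g|)))$ unless $g=0$ and $u=v$. So $K$ is a symmetric centred matrix with entries $O(1/n)$. For the same reason, every centred matrix $Z$ with entries $n^{O(1)}$ satisfies
\begin{equation}\label{eq:trace}
\sum_{|g|\le L/d}\ex\sum_{u\in Y_0,\,v\in Y_g}Z(u,v)=\frac dn\tr(\Sigma Z)+\negl.
\end{equation}

\begin{lemma}\label{nondeg}
All eigenvalues of $\Sigma$ are at least a positive constant. For $\tau\in[0,1]$, the matrix $M_\tau\coloneqq K(I+\tau K)^{-1}$ is symmetric and centred, and its entries are $O(1/n)$.
\end{lemma}
\begin{proof}
We have $\Sigma\one=\one$, so consider $f\in\bR^V$ with $f(V)=0$. Put
\[
\chi(s)\coloneqq\sum_{g\ge1}\ex[f(Y_g)\mid E_0^+=s],\qquad \eta(e)\coloneqq f(e^\circ)+\chi(e^+)-\chi(e^-).
\]
The variables $\eta(E_g)$ are martingale differences. Their partial sums differ from those of $f(Y_g)$ by a telescoping term, so the two sequences have the same asymptotic variance. That is, $\q[\eta^2]=\frac dnf^{\mathsf T}\Sigma f$.

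For $a\in\cA_D$, the sums of $\eta$ over the steps of $a^D$ and of $a$ differ by $f(D)$. So $f(D)^2$ is at most a constant times the sum of $\eta^2$ over these steps. Each ordered edge occurs for $O(n^{R+d-k})$ pairs $(D,a)$. Summing over all pairs and dividing by $n^R$ gives
\[
\binom{n-2}{d-1}f^{\mathsf T}f=\sum_Df(D)^2=O(n^{d-k})\sum_e\eta(e)^2=O(n^{d-1})f^{\mathsf T}\Sigma f.
\]
This proves the first claim. It follows that $I+\tau K=(1-\tau)I+\tau\Sigma$ has an inverse of operator norm $O(1)$. The rows of $K$ have Euclidean norm $O(n^{-1/2})$, so the second claim follows from $M_\tau=K-\tau K(I+\tau K)^{-1}K$.
\end{proof}

\section{Counting almost spanning cycles}\label{sec:almost}
From now on $t$ is a multiple of $d$ with $n^{1/3}\le t\le n$. For $x\in V^t$, let $w(x)$ be the product of $p(e)$ over the $t/d$ cyclic intervals $e$ of $x$ that have length $k$ and end at multiples of $d$. Here $p(e)\coloneqq0$ if $e$ is not an ordered edge. Note that $w$ is invariant under rotation by $d$ positions. Write $w(\cF)$ for the total weight of a set $\cF$, and put
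\[
W_t\coloneqq w((V)_t),\qquad\beta_t\coloneqq(n)_t/n^t.
\]
This section is devoted to the following lemma.

\begin{lemma}[Iteration Lemma]\label{iteration}
If $t\le n-2n^{1/3}$ and $W_t\ge\beta_t/n$, then
\[
\frac{W_{t+d}}{\beta_{t+d}}=\frac{W_t}{\beta_t}\left(1-\frac d{2n}\tr M_{t/n}+\tO\bigl((n-t)^{-3/2}\bigr)\right).
\]
\end{lemma}

\subsection{Further notation}
For $x\in(V)_t$ let $U(x)\coloneqq V\setminus x$. A set $\cF\subseteq(V)_t$ is \emph{negligible} if $w(\cF)<\exp(-L)\beta_t$. For $\phi\colon V^m\to\bR$, let $\phi^*(x)$ be the average of $\phi$ over the cyclic intervals of $x$ that have length $m$ and end at multiples of $d$.

A function $f\colon V^m\to\bR$ is \emph{tame} if $|f|=O(\mathsf P)$ for some distribution $\mathsf P$ on $V^m$ under which each entry, given the earlier ones, takes any given value with probability $O(1/n)$. For possibly empty words $o,o'$ with $\pi(o)\pi(o')>0$, define the \emph{bridge}
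\[
b_{o,o'}(y)\coloneqq\frac{\pi(oyo')}{\pi(o)\pi(o')}.
\]
On the words $y$ of any fixed length $m\ge L$, this function is tame and has total mass $1+\negl$, by Lemma~\ref{mixing}. If $|o|\ge k$ and $\pi(o)>0$, then $b_{o,o}$ depends only on the first and last $k$ entries of $o$, and
\begin{equation}\label{eq:cut}
w(oy)=\pi(o)b_{o,o}(y).
\end{equation}
If $\pi(o)=0$, then $w(oy)=0$. In particular,
\begin{equation}\label{eq:mass}
w(V^t)=1+\negl\qquad\text{and}\qquad w(x)=O(\pi(x))\text{ for all }x\in V^t.
\end{equation}

\subsection{Entropy analysis}
We first show that a non-negligible family of cycles has the same local statistics as the walk, and that the vertices it misses are close to uniformly distributed.

\begin{lemma}[Entropy Lemma]\label{entropy}
Suppose that $\cF\subseteq(V)_t$ is not negligible. Choose $x\in\cF$ with probability proportional to $w(x)$. Let $u_1,\dots,u_j$ be a uniformly random ordering of $U(x)$, where $j=n-t$, and put $j'\coloneqq\lfloor2j/3\rfloor$.
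\begin{enumerate}
\item If $m\le L$ and $\phi\colon V^m\to[-1,1]$, then $\ex\phi^*(x)\le\pi[\phi]+O(t^{-1/2}\ln^7n)$.
\item The relative entropy $\cD'$ of $(u_1,\dots,u_{j'})$ with respect to the uniform distribution on $(V)_{j'}$ is $O(\ln^6n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
As a reference measure, take the product of $w/w(V^t)$ and the uniform distribution on $V^j$. The relative entropy of $(x,u_1,\dots,u_j)$ with respect to this measure is
\begin{equation}\label{eq:Dupper}
\cD=\ln\frac{w(V^t)}{w(\cF)}+\ln\frac{n^j}{j!}\le\ln\frac{n^n}{n!}+O(L)\le n+O(L).
\end{equation}

Split the $t$ positions into $N$ cyclic intervals, called \emph{blocks}. Each block consists of whole letters and has length between $3L$ and $6L$. Independently of $x$ and the $u_i$, give the blocks independent uniform labels from $[0,1]$. Take $j$ further such labels, sort them as $\alpha_1>\dots>\alpha_j$, and give $u_i$ the label $\alpha_i$. The vertex sets of the blocks and the singletons of $U(x)$ partition $V$ into \emph{parts}. Given $x$, the labels of the parts are independent and uniform.

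Reveal the blocks and the $u_i$ in decreasing order of label. We apply the chain rule for fixed labels and then average over the labels. This writes $\cD=\sum_B\cD_B+\sum_i\cD_i$, with one term for each block and one for each $u_i$. When estimating a term, we let $A$ be the set of vertices that have not been revealed before it.

\emph{The term of a block $B$.} Let $o$ be the content of the block preceding $B$ if that block is revealed before $B$, and the empty word otherwise. Define $o'$ in the same way from the block following $B$, and put $b\coloneqq b_{o,o'}$. We claim that the reference law of $B$ given the revealed data is $(1+\negl)b$. If no block has been revealed, this follows from~\eqref{eq:cut}. Otherwise, the maximal unrevealed interval containing $B$ has law proportional to the bridge between the revealed blocks at its ends. On each side of $B$ this interval has either no positions or at least $3L$ of them. Summing these out with Lemma~\ref{mixing}(iii) proves the claim.

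Let $\theta\in[0,1]$. For $y\in V^{|B|}$ put $\phi_0(y)\coloneqq\phi(y_{2L-m+1},\dots,y_{2L})-\pi[\phi]$ and $\psi\coloneqq\exp(\theta\phi_0)$. Lemma~\ref{mixing}(iii) gives $b[\psi]\le1+O(\theta^2)+\negl$. By~\eqref{eq:var},
\[
\cD_B\ge\theta\,\ex\phi_0(x_B)-\ex\ln\sum_{y\in A^{|B|}}b(y)\psi(y)+\negl.
\]
Condition on $x$, on the label $\alpha$ of $B$, and on the labels of its two neighbours. This determines $b$. Call an entry of $y$ \emph{repeated} if it lies in one of these three parts, or in the same part as an earlier entry of $y$. Let $\rho(y)$ be the number of repeated entries. The other entries lie in different parts, each of which is unrevealed independently with probability $\alpha$. So $y\in A^{|B|}$ with probability at most $\alpha^{|B|-\rho(y)}$.

Under the distribution witnessing that $b$ is tame, each entry is repeated with conditional probability at most some $\eta=\Theta(L^2/n)$. Hence, for a constant $C\ge1$,
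\[
b[\psi\alpha^{-\rho}]\le b[\psi]+C\bigl((1+\eta/\alpha)^{6L}-1\bigr)\le\bigl(1+O(\theta^2)+\negl\bigr)(1+\eta/\alpha)^{6CL}.
\]
We have $-\int_0^1\ln\alpha\,\mathrm d\alpha=1$ and $\int_0^1\ln(1+\eta/\alpha)\,\mathrm d\alpha=O(\eta\ln n)$. So Jensen's inequality gives
\begin{equation}\label{eq:block}
\cD_B\ge|B|+\theta\,\ex\phi_0(x_B)-O(\theta^2)-O(L^3\ln n/n).
\end{equation}

\emph{The term of $u_i$.} Suppose that $i<j$, and condition on $u_1,\dots,u_{i-1}$ only. Let $\nu$ be the conditional law of $u_i$, and let $\nu_0$ be uniform on $V\setminus\{u_1,\dots,u_{i-1}\}$. A vertex $v$ of this set lies in $U(x)$ with probability $(j-i+1)\nu(v)$. So, given $\alpha_i$ as well, it lies in $A$ with probability $\alpha_i+(1-\alpha_i)(j-i+1)\nu(v)$. The label $\alpha_i$ has distribution $\mathrm{Beta}(j-i+1,i)$, so $\ex[(1-\alpha_i)/\alpha_i]=i/(j-i)$. Therefore every $\psi\colon V\to[0,2]$ determined by $u_1,\dots,u_{i-1}$ satisfies
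\begin{equation}\label{eq:single}
\ex\left[\frac{\psi(A)}{\alpha_in}\,\middle|\,u_1,\dots,u_{i-1}\right]\le\Bigl(1-\frac{i-1}n\Bigr)\nu_0[\psi]+\frac{i-1}n\,\nu[\psi]+\frac2{j-i}.
\end{equation}
For $i>j'$ take $\psi\coloneqq1$. For $i\le j'$ take $\psi\coloneqq3\nu/(2\nu+\nu_0)$ on the support of $\nu_0$. In the second case $\frac13\nu_0[\psi]+\frac23\nu[\psi]=1$, and $\nu[\psi]\ge1$ by the Cauchy--Schwarz inequality, while $(i-1)/n\le2/3$. So in both cases the right side of~\eqref{eq:single} is at most $1+2/(j-i)$. By~\eqref{eq:var} and Jensen's inequality,
\[
\cD_i\ge\ex\,\nu[\ln\psi]-\ex\ln\alpha_i-\frac2{j-i}.
\]
For $i=j$ we use $\cD_j\ge0\ge-\ex\ln\alpha_j-O(\ln n)$. Now $-\sum_i\ex\ln\alpha_i=j$. By Lemma~\ref{mixture} and the chain rule, the terms $\ex\,\nu[\ln\psi]$ sum to $\Omega(\cD'/\ln n)$. Thus
\[
\sum_i\cD_i\ge j+\Omega(\cD'/\ln n)-O(\ln n).
\]

Combining this with~\eqref{eq:Dupper} and~\eqref{eq:block}, we obtain
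\[
\theta\sum_B\ex\phi_0(x_B)+\Omega(\cD'/\ln n)\le O(N\theta^2+\ln^5n).
\]
Taking $\theta=0$ gives~(ii). For~(i), take $\theta=t^{-1/2}$, use $N\ge t/(6L)$, and average over the $t/d$ rotations of the partition into blocks.
\end{proof}

\subsection{The missed set is likely to be typical}
A \emph{form} of degree $\kappa\in\{1,2,3\}$ is a function on $\bR^V$ of the shape
\[
T(\xi)=n^{-\kappa}\sum_{v\in(V)_\kappa}c(v)\,\xi(v_1)\cdots\xi(v_\kappa).
\]
Its \emph{norm} is $\|T\|\coloneqq\max|c|$. For a set $U\subseteq V$ of size $J$, put $\xi_U\coloneqq\frac nJ\one_U-\one$. Given a family $\cT$ of forms, we call $U$ \emph{$\cT$-typical} if
\[
|T(\xi_U)|\le\|T\|\,J^{-\kappa/2}\ln^{22}n\qquad\text{for every }T\in\cT\text{, where $\kappa$ is the degree of }T.
\]

\begin{lemma}\label{typical}
Suppose that $j\coloneqq n-t\ge n^{1/3}$ and $j\le J\le j+10L$. Let $\cT$ be a family of $n^{O(L)}$ forms. Let $\cF$ be the set of $x\in(V)_t$ for which $U(x)$ is contained in a $J$-set that is not $\cT$-typical. Then $\cF$ is negligible.
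\end{lemma}
\begin{proof}
We may assume that all forms have norm $1$. Put $\alpha\coloneqq J/(2n)$ and $q\coloneqq2\lceil\ln^7n\rceil$. For $S\subseteq V$ write $\hat\xi_S\coloneqq\alpha^{-1}\one_S-\one$. Let $\cB$ consist of the sets $S$ with $|T(\hat\xi_S)|\ge\frac12J^{-\kappa/2}\ln^{22}n$ for some $T\in\cT$. Let $\cB'$ consist of the sets obtained from members of $\cB$ by deleting at most $10L$ vertices. By a \emph{random half} of a set we mean a uniformly random subset of it.

First let $S$ contain each vertex independently with probability $\alpha$. Then $\ex\hat\xi_S(v)=0$, and $|\ex\hat\xi_S(v)^a|\le\alpha^{1-a}$ for $a\ge2$. In the expansion of $\ex T(\hat\xi_S)^q$, a term vanishes if some vertex occurs in it exactly once. The other terms follow at most $(\kappa q)^{\kappa q}$ patterns of coincidences. A pattern with $i\le\kappa q/2$ distinct vertices contributes at most $(\alpha n)^{i-\kappa q}$. Hence
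\[
\bigl(\ex T(\hat\xi_S)^q\bigr)^{1/q}=O(J^{-\kappa/2}\ln^{21}n).
\]
Markov's inequality and a union bound give $\pr[S\in\cB]\le\exp(-q)$. Deleting a vertex multiplies the probability of a set by at most $n$, so $\pr[S\in\cB']\le n^{O(L)}\exp(-q)$. We can view $S$ as a random half of a binomial set of density $J/n$. The latter has size $j$ with probability at least $n^{-O(L)}$. So a random half of a uniformly random $j$-set lies in $\cB'$ with probability at most $\exp(-q/2)$.

Now let $x\in\cF$, as witnessed by $U\supseteq U(x)$ and $T\in\cT$, and let $S$ be a random half of $U$. As $T$ is multilinear, $\ex T(\hat\xi_S)=T(\xi_U)$. By Lemma~\ref{bonami}, we have $S\in\cB$ with probability $\Omega(1)$. So the random half $S\cap U(x)$ of $U(x)$ lies in $\cB'$ with probability $\Omega(1)$.

Suppose that $\cF$ is not negligible. Choose $u_1,\dots,u_j$ as in Lemma~\ref{entropy}, and independently let $i^*$ have distribution $\mathrm{Bin}(j,1/2)$. The event that $i^*\le j'$ and $\{u_1,\dots,u_{i^*}\}\in\cB'$ has probability $\Omega(1)$. If $(u_1,\dots,u_{j'})$ were uniform on $(V)_{j'}$, it would have probability at most $\exp(-q/2)$. Now~\eqref{eq:event} gives $\cD'=\Omega(\ln^7n)$, contrary to Lemma~\ref{entropy}(ii).
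\end{proof}

Next we estimate sums of tame functions over a typical set. For a $J$-set $U$, define the symmetric centred matrix
\[
\zeta_U(u,v)\coloneqq\xi_U(u)\xi_U(v)-\frac nJ\one_{u=v}+\frac1J.
\]

\begin{lemma}\label{expansion}
Let $m\le10L$, and let $f\colon V^m\to\bR$ be tame. There is a family $\cT_f$ of $n^{O(L)}$ forms such that the following holds for every $\cT_f$-typical set $U$ of size $J\ge n^{1/3}$. Writing $\xi=\xi_U$ and $\zeta=\zeta_U$, we have
\begin{equation}\label{eq:sizes}
f[\xi(y_i)]=\tO(J^{-1/2})\text{ for all }i,\qquad f[\zeta(y_i,y_{i'})]=\tO(J^{-1})\text{ for all }i<i',
\end{equation}
and
\begin{equation}\label{eq:expansion}
\Bigl(\frac nJ\Bigr)^m\sum_{y\in(U)_m}f(y)=\Bigl(1-\frac1J\binom m2\Bigr)f[1]+\sum_if[\xi(y_i)]+\sum_{i<i'}f[\zeta(y_i,y_{i'})]+\tO(J^{-3/2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\cT_f$ consist of the forms that appear below; none of them depends on $U$. Write $\xi_i\coloneqq\xi(y_i)$, let $\mathsf P$ witness that $f$ is tame, and let $f'$ be $f$ times the indicator of $(V)_m$. The left side of~\eqref{eq:expansion} is $f'[\prod_i(1+\xi_i)]$. We use the identity
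\[
\prod_i(1+\xi_i)=1+\sum_i\xi_i+\sum_{i<i'}\xi_i\xi_{i'}+\sum_{i_1<i_2<i_3}\xi_{i_1}\xi_{i_2}\xi_{i_3}\prod_{i<i_1}(1+\xi_i).
\]

Consider the last sum. Fix $i_1<i_2<i_3$ and the prefix $y'$ of $y$ of length $i_1-1$. Summing $f'\xi_{i_1}\xi_{i_2}\xi_{i_3}$ over the other entries gives a cubic form of norm $O(\mathsf P(y'))$. Its value is $\tO(J^{-3/2})\mathsf P(y')$. Under $\mathsf P$, the mean of $\xi_i$ given the earlier entries is a linear form of norm $O(1)$. Since $1+\xi\ge0$, we get
\[
\mathsf P\Bigl[\prod_{i<i_1}(1+\xi_i)\Bigr]\le\bigl(1+\tO(J^{-1/2})\bigr)^m=O(1).
\]
So the last sum contributes $\tO(J^{-3/2})$.

Under $\mathsf P$, two different pairs of entries both coincide with probability $O(n^{-2})$. Inclusion--exclusion therefore gives
\[
f'[1]=f[1]-\sum_{i<i'}f[\one_{y_i=y_{i'}}]+\tO(n^{-2}).
\]
For $\kappa\le2$, the probability that $\kappa$ given entries take given distinct values and $y\notin(V)_m$ is $\tO(n^{-\kappa-1})$. So $f'[\xi_i]-f[\xi_i]$ and $f'[\xi_i\xi_{i'}]-f[\xi_i\xi_{i'}\one_{y_i\ne y_{i'}}]$ are forms of norm $\tO(1/n)$. Their values are $\tO(J^{-3/2})$.

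Finally, $\xi^2=(n/J-2)\xi+n/J-1$ pointwise, and hence
\[
\zeta(y_i,y_{i'})=\xi_i\xi_{i'}\one_{y_i\ne y_{i'}}-\one_{y_i=y_{i'}}+\frac1J+\Bigl(\frac nJ-2\Bigr)\xi_i\one_{y_i=y_{i'}}.
\]
The linear form $f[\xi_i\one_{y_i=y_{i'}}]$ has norm $O(1/n)$, so the last term contributes $\tO(J^{-3/2})$ to $f[\zeta(y_i,y_{i'})]$. This proves~\eqref{eq:expansion}. It also proves~\eqref{eq:sizes}, since $f[\xi_i]$ and $f[\xi_i\xi_{i'}\one_{y_i\ne y_{i'}}]$ are forms of norm $O(1)$ and $f[\one_{y_i=y_{i'}}]=O(1/n)$.
\end{proof}

\subsection{Lengthening the cycle}
We can now prove the main lemma of this section.

\begin{proof}[Proof of Lemma~\ref{iteration}]
Put $m\coloneqq4L+d$, $J\coloneqq n-t+m$ and $M\coloneqq M_{t/n}$. Write the members of $(V)_t$ and $(V)_{t+d}$ as $oy$, where $|o|=t-m$. We call $y$ the \emph{window}, and we only consider $o$ with $\pi(o)>0$. Given $o$, let $U\coloneqq V\setminus o$, which has size $J$. Write $\xi\coloneqq\xi_U$, $\zeta\coloneqq\zeta_U$ and $b\coloneqq b_{o,o}$. For $i\in\{m,m+d\}$ and a centred matrix $Z$, put
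\[
F_i\coloneqq\Bigl(\frac nJ\Bigr)^i\sum_{y\in(U)_i}b(y),\qquad Q(Z)\coloneqq\frac1n\tr(Z\zeta)=\frac1n\xi^{\mathsf T}Z\xi-\frac1J\tr Z.
\]
By~\eqref{eq:cut},
\begin{equation}\label{eq:W}
W_t=\sum_o\pi(o)(J/n)^mF_m,\qquad W_{t+d}=\sum_o\pi(o)(J/n)^{m+d}F_{m+d}.
\end{equation}

Let $y^*$ denote the middle letter of $y\in V^m$. Let $\cT$ be the union of the families $\cT_f$ over the following $n^{O(1)}$ tame functions:
\begin{itemize}
\item all bridges $b=b_{o,o}$, on $V^m$ and on $V^{m+d}$;
\item the corresponding functions $f_b(y,v)\coloneqq b(y)\sum_{u\in y^*}M(u,v)$ on $V^{m+1}$;
\item the rows of $M$, and the functions $K/n$, $M/n$ and $\Sigma M/n$ on $V^2$.
\end{itemize}
Call $o$ \emph{good} if $U$ is $\cT$-typical. For good $o$, Lemma~\ref{expansion} gives
\begin{equation}\label{eq:small}
F_m=1+\tO(J^{-1/2}),\quad\|M\xi\|_\infty=\tO(J^{-1/2}),\quad Q(K),\,Q(M),\,Q(\Sigma M)=\tO(J^{-1}).
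\end{equation}
By Lemma~\ref{typical}, the sequences $oy$ for which $o$ is not good form a negligible subset of $(V)_t$, and likewise of $(V)_{t+d}$. Choose $x=oy\in(V)_t$ with probability $w(x)/W_t$. As $W_t\ge\beta_t/n$, the word $o$ is good with probability $1-\negl$. The random variables whose means we take below are all $n^{O(1)}$, so the other words $o$ may be ignored.

\emph{Step 1: comparing the two windows.} Fix a good $o$, and expand $F_m$ and $F_{m+d}$ by~\eqref{eq:expansion}. Group the terms of the two sums there according to the one or two letters that they involve. These letters cut the rest of the window into two or three possibly empty gaps. Call a gap \emph{long} if it has at least $L$ positions; at least one gap is long. The \emph{type} of a group records which gaps are long and the lengths of the others. By Lemma~\ref{mixing}(iii), the contribution of a group is determined up to $\negl$ by its type, whichever window we use.

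A type with exactly one long gap occurs once in each window, so it cancels in $F_{m+d}-F_m$. A letter between two long gaps is, up to a factor $1+\negl$, distributed as $Y_0$ and independent of the other letter. Since $\zeta$ is centred and $\pr[v\in Y_0]=d/n$, a two-letter group with such a letter contributes $\negl$.

Two kinds of type remain. One is a single letter between long gaps. The other is a pair of letters $g$ apart, where $1\le g\le L/d$, with both outer gaps long. Each of these types occurs exactly once more in the longer window. As $\ex\xi(Y_0)=0$, they add up to
\[
\ex\sum_{\{u,v\}\in\binom{Y_0}2}\zeta(u,v)+\sum_{g=1}^{L/d}\ex\sum_{u\in Y_0,\,v\in Y_g}\zeta(u,v)=\frac d{2n}\bigl(\tr(\Sigma\zeta)-\tr\zeta\bigr)=\frac d2Q(K),
\]
up to $\negl$, where we used~\eqref{eq:trace}. Together with~\eqref{eq:small}, this gives
\[
\frac{F_{m+d}}{F_m}=1-\frac1J\sum_{i=0}^{d-1}(m+i)+\frac d2Q(K)+\tO(J^{-3/2}).
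\]
Also $\beta_{t+d}/\beta_t=(J/n)^d\prod_{i=0}^{d-1}(1-(m+i)/J)$. So~\eqref{eq:W} yields
\begin{equation}\label{eq:step1}
\frac{W_{t+d}}{\beta_{t+d}}=\frac{W_t}{\beta_t}\Bigl(1+\frac d2\,\ex Q(K)+\tO(J^{-3/2})\Bigr).
\end{equation}

\emph{Step 2: computing $\ex Q(K)$.} Let $\psi_x\coloneqq\frac nJM\one_{U(x)}\in\bR^V$. Then $\psi_x(V)=0$, and $\psi_x$ does not change when $x$ is rotated. Since the law of $x$ is invariant under rotation by a letter,
\begin{equation}\label{eq:rotate}
\frac td\,\ex\psi_x(y^*)+\ex\psi_x(U(x))=0.
\end{equation}
We evaluate both terms for good $o$. As $\one_{U(x)}=\frac Jn(\xi+\one)-\one_y$ and $M$ is centred,
\begin{equation}\label{eq:second}
\psi_x(U(x))=\frac Jn\xi^{\mathsf T}M\xi-2\cdot\one_y^{\mathsf T}M\xi+\frac nJ\one_y^{\mathsf T}M\one_y=JQ(M)+\tr M+\tO(J^{-1/2}).
\end{equation}
Given $o$, the window has law proportional to $b$ on $(U)_m$. Thus
\[
F_m\,\ex[\psi_x(y^*)\mid o]=\Bigl(\frac nJ\Bigr)^{m+1}\sum_{(y,v)\in(U)_{m+1}}f_b(y,v).
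\]
Expand the right side by~\eqref{eq:expansion}. The terms that do not involve $v$ vanish, because $M\one=0$. Up to $\tO(J^{-3/2})$, we are left with
\[
b\bigl[(M\xi)(y^*)\bigr]+\sum_{i=1}^mb\Bigl[\sum_{u\in y^*}(M\zeta)(u,y_i)\Bigr].
\]
The entries of $M\xi$ sum to zero and $M\zeta$ is centred. So by Lemma~\ref{mixing}(iii) the first term is $\negl$, as is the contribution of the letters more than $L/d$ letters away from $y^*$. The other letters have $L$ positions of the window on either side. Their joint law is therefore that of $(Y_g)_{|g|\le L/d}$, up to a factor $1+\negl$. By~\eqref{eq:trace} and~\eqref{eq:small},
\begin{equation}\label{eq:first}
\ex[\psi_x(y^*)\mid o]=d\,Q(\Sigma M)+\tO(J^{-3/2}).
\end{equation}

Substitute~\eqref{eq:second} and~\eqref{eq:first} into~\eqref{eq:rotate}, and note that $JQ(M)=(n-t)Q(M)+\tO(J^{-1})$. We obtain
\[
\ex Q\bigl(t\Sigma M+(n-t)M\bigr)=-\tr M+\tO(nJ^{-3/2}).
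\]
But $t\Sigma M+(n-t)M=(nI+tK)M=nK$. Hence $\ex Q(K)=-\frac1n\tr M+\tO(J^{-3/2})$, and the lemma follows from~\eqref{eq:step1}.
\end{proof}

\section{Absorbing the remaining vertices}\label{sec:absorb}
The error in Lemma~\ref{iteration} grows as $t$ approaches $n$. For the final steps we use the following estimate instead.

\begin{lemma}\label{absorb}
If $n/2\le t\le n-d$ and $W_t\ge\beta_t/n$, then $W_{t+d}/\beta_{t+d}=(1+\tO(n^{-1/2}))W_t/\beta_t$.
\end{lemma}
\begin{proof}
Take $R$ and $\cA_D$ from Lemma~\ref{paths}(ii), and put $\sigma_D\coloneqq\sum_{a\in\cA_D}\pi(a^D)=\Theta(n^{-d})$. Define $\phi_D$ on $V^R$ and $\phi$ on $V^{R+d}$ by
\[
\phi_D(a)\coloneqq\frac{\pi(a^D)}{\sigma_D\,\pi(a)}\quad(a\in\cA_D),\qquad\qquad\phi(a')\coloneqq\binom nd^{-1}\sum_{(D,a)\colon a^D=a'}\frac1{\sigma_D},
\]
with $\phi_D\coloneqq0$ outside $\cA_D$. These functions are $O(1)$, and $\pi[\phi_D]=\pi[\phi]=1$.

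Suppose that $x\in(V)_t$ ends in $a\in\cA_D$, where $D\subseteq U(x)$. Replacing $a$ by $a^D$ gives a sequence $x'\in(V)_{t+d}$. As $a$ and $a^D$ have the same first and last state, $w(x')=w(x)\pi(a^D)/\pi(a)$. Every $x'\in(V)_{t+d}$ ending in $a^D$ arises exactly once in this way. Sum over $D$ and $a$ with weight $\binom nd^{-1}\sigma_D^{-1}$, and use rotation invariance on both sides. This gives
\begin{equation}\label{eq:double}
\sum_{x'\in(V)_{t+d}}w(x')\phi^*(x')=\binom nd^{-1}\sum_{x\in(V)_t}w(x)\sum_{D\subseteq U(x)}\phi_D^*(x).
\end{equation}

By Lemma~\ref{entropy}(i), the sequences $x$ with $\phi_D^*(x)>1+n^{-1/2}\ln^8n$ form a negligible set. The same holds for deviations in the other direction, and for $\phi$ on $(V)_{t+d}$. There are $O(n^d)$ such sets, and $\binom{n-t}d/\binom nd=(1+O(1/n))\beta_{t+d}/\beta_t$. Dividing~\eqref{eq:double} by $\beta_{t+d}$, we get
\[
\bigl(1+\tO(n^{-1/2})\bigr)\frac{W_{t+d}}{\beta_{t+d}}=\bigl(1+\tO(n^{-1/2})\bigr)\frac{W_t}{\beta_t}+\negl.\qedhere
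\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $\tau\in[0,1]$ put $\varphi(\tau)\coloneqq-\frac12\ln\det(I+\tau K)$. Then $\varphi(0)=0$, $\varphi'(\tau)=-\frac12\tr M_\tau$ and $\varphi''(\tau)=\frac12\tr M_\tau^2$. By Lemma~\ref{nondeg}, the functions $\varphi$, $\varphi'$ and $\varphi''$ are $O(1)$. In particular, $\det\Sigma=\Theta(1)$. Let
\[
\varepsilon_t\coloneqq\ln(W_t/\beta_t)-\varphi(t/n).
\]

Let $t_0$ be the least multiple of $d$ with $t_0\ge n^{1/3}$. By~\eqref{eq:mass} and Lemma~\ref{mixing}(i), the sequences in $V^{t_0}$ with two equal entries have total weight $O(t_0^2/n)$. So $W_{t_0}$ and $\beta_{t_0}$ are both $1+O(n^{-1/3})$, and $\varepsilon_{t_0}=O(n^{-1/3})$.

As long as $|\varepsilon_t|\le1$, we have $W_t\ge\beta_t/n$. Then Lemmas~\ref{iteration} and~\ref{absorb} give
\[
\varepsilon_{t+d}-\varepsilon_t=\begin{cases}\tO((n-t)^{-3/2})&\text{if }t\le n-2n^{1/3},\\ \tO(n^{-1/2})&\text{otherwise}.\end{cases}
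\]
These bounds sum to $\tO(n^{-1/6})$. By induction, $|\varepsilon_t|\le1$ for all $t$, and $\varepsilon_n=\tO(n^{-1/6})$. Hence
\[
W_n=\bigl(1+O(n^{-1/7})\bigr)\frac{n!}{n^n\sqrt{\det\Sigma}}.
\]

By symmetry, all Hamilton $\ell$-cycles of $K_n^{(k)}$ arise from equally many orderings of $V$. So exactly $n!\,\Psi_\ell(G)/\Psi_\ell(K_n^{(k)})$ orderings give a Hamilton $\ell$-cycle of $G$. For each of them, the factors $r$ in~\eqref{eq:p} cancel around the cycle, and the weight is $\lambda^{-n/d}\prod_vz_v=\exp(-nh_\ell(G))$. All other orderings have weight $0$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Theorem~\ref{main} applies because $\delta_{k,\ell}\le1/2$, so we only need to bound $h_\ell(G)$. A state extends to at most $n^{d-1}\Delta(G)$ ordered edges. Hence $d\,h_\ell(G)\le\ln(n^{d-1}\Delta(G))$, which gives the upper bound.

For the lower bound we use a result of Kwan, Safavi and Wang~\cite[Theorem~6.1]{KSW}, in the form stated in~\cite[Section~3.3]{JX}. It says that if $\delta(G)>n/2$, then there are edge weights $\mathbf x(e)\geq0$ which sum to $1$ at every vertex and satisfy
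\[
\sum_{e\in E(G)}\mathbf x(e)\ln\frac1{\mathbf x(e)}\ge\frac nk\ln\left(\frac{\delta(G)}n\binom n{k-1}\right).
\]
Give each ordering of each edge $e$ the probability $\mathbf x(e)/(n(k-1)!)$. This distribution is invariant under permuting the entries, and each entry is uniform, so it is a balanced circulation. Its entropy is at least $\ln(\delta(G)(n)_{k-1})$, while $H(e^-)\le\ell\ln n$. Thus $d\,h_\ell(G)\ge\ln(n^{d-1}\delta(G))-O(1/n)$, as required.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}
For tight cycles, the bound of Joos and Xie~\cite{JX} corresponds to restricting to circulations that come from fractional matchings and replacing $H(e^-)$ by $\ln\,(n)_{k-1}$, as in the last proof. This can lose an exponential factor. Let $k=3$ and $6\mid n$, and let $V$ consist of two copies of $\bZ_{n/2}$. Take as edges all triples meeting both copies, and those triples inside one copy whose sum is divisible by $3$. This $3$-graph is vertex-transitive, has density $5/6+o(1)$, and has minimum codegree $(2/3+o(1))n$. The bound of~\cite{JX} is $(5/6+o(1))^nn!$. On the other hand, the uniform circulation $\q$ is balanced, and $e^-$ lies inside one copy with probability $2/5+o(1)$. So $h(\q)=\ln n+\frac25\ln\frac23+o(1)$. For large $n$, Theorem~\ref{main} then gives more than $0.85^nn!$ tight Hamilton cycles.

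We have not optimised the error term in Theorem~\ref{main}, and we expect that it can be improved to $O(1/n)$. We also leave open whether~\eqref{eq:known} holds for $\delta_{k,\ell}<\delta\le1/2$. By Theorem~\ref{main}, this is now a question about the concave maximisation problem that defines $h_\ell(G)$.

Finally, our argument needs $\gamma>0$. At the exact threshold the maximum entropy walk can be periodic, as in the complete balanced bipartite graph. It would be interesting to find the correct formula in that range.

\begin{thebibliography}{99}
\bibitem{BS} A.~Barvinok and A.~Samorodnitsky, \emph{Computing the partition function for perfect matchings in a hypergraph}, Combin. Probab. Comput. \textbf{20} (2011), 815--835.
\bibitem{CKa} B.~Cuckler and J.~Kahn, \emph{Entropy bounds for perfect matchings and Hamiltonian cycles}, Combinatorica \textbf{29} (2009), 327--335.
\bibitem{CKb} B.~Cuckler and J.~Kahn, \emph{Hamiltonian cycles in Dirac graphs}, Combinatorica \textbf{29} (2009), 299--326.
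\bibitem{D} G.~A. Dirac, \emph{Some theorems on abstract graphs}, Proc. London Math. Soc. (3) \textbf{2} (1952), 69--81.
\bibitem{DW} A.~Divoux and S.~Wang, \emph{The maximum number of Hamiltonian cycles in tournaments}, arXiv:2610.23755 (2026).
\bibitem{FHM} A.~Ferber, L.~Hardiman and A.~Mond, \emph{Counting Hamilton cycles in Dirac hypergraphs}, Combinatorica \textbf{43} (2023), 665--680.
\bibitem{FKS} A.~Ferber, M.~Krivelevich and B.~Sudakov, \emph{Counting and packing Hamilton $\ell$-cycles in dense hypergraphs}, J. Comb. \textbf{7} (2016), 135--157.
\bibitem{GGJKO} S.~Glock, S.~Gould, F.~Joos, D.~K\"uhn and D.~Osthus, \emph{Counting Hamilton cycles in Dirac hypergraphs}, Combin. Probab. Comput. \textbf{30} (2021), 631--653.
\bibitem{JX} F.~Joos and X.~Xie, \emph{Counting tight Hamilton cycles in Dirac hypergraphs}, arXiv:2604.14978 (2026).
\bibitem{KMO} D.~K\"uhn, R.~Mycroft and D.~Osthus, \emph{Hamilton $\ell$-cycles in uniform hypergraphs}, J. Combin. Theory Ser. A \textbf{117} (2010), 910--927.
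\bibitem{KSW} M.~Kwan, R.~Safavi and Y.~Wang, \emph{Counting perfect matchings in Dirac hypergraphs}, Combinatorica \textbf{46} (2026), article~5; arXiv:2408.09589.
\bibitem{McC} P.~McCullagh, \emph{An asymptotic approximation for the permanent of a doubly stochastic matrix}, J. Stat. Comput. Simul. \textbf{84} (2014), 404--414.
\bibitem{MP} R.~Montgomery and M.~Pavez-Sign\'e, \emph{Counting spanning subgraphs in dense hypergraphs}, Combin. Probab. Comput. \textbf{33} (2024); arXiv:2308.07195.
\bibitem{OD} R.~O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.
\bibitem{P} W.~Parry, \emph{Intrinsic Markov chains}, Trans. Amer. Math. Soc. \textbf{112} (1964), 55--66.
\bibitem{R} J.~Radhakrishnan, \emph{An entropy proof of Bregman's theorem}, J. Combin. Theory Ser. A \textbf{77} (1997), 161--164.
\bibitem{RRS} V.~R\"odl, A.~Ruci\'nski and E.~Szemer\'edi, \emph{An approximate Dirac-type theorem for $k$-uniform hypergraphs}, Combinatorica \textbf{28} (2008), 229--260.
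\bibitem{SSS} G.~N. S\'ark\"ozy, S.~M. Selkow and E.~Szemer\'edi, \emph{On the number of Hamiltonian cycles in Dirac graphs}, Discrete Math. \textbf{265} (2003), 237--250.
\end{thebibliography}
\end{document}
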